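\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Xcal}{\mathcal{X}}
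\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Finiteness for CM curves of genus 3 with few primes of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every finite set $S$ of primes, only finitely many genus 3 curves over $\Qbar$ have a simple jacobian with complex multiplication and potentially good reduction outside $S$. The CM field and the order are arbitrary, and the discriminant is bounded in terms of $\#S$ alone. This answers a question of Habegger and Pazuki in the case of simple jacobians. In place of GRH, the proof uses the zero-free half-plane for Dedekind zeta functions from a recent preprint of B.~Liu.
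\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Serre and Tate \cite{ST68}, an abelian variety with complex multiplication acquires good reduction everywhere over a suitable number field. A curve whose jacobian has CM need not do so, because its stable reduction can be reducible. Over a fixed number field, Faltings \cite{Fal83} showed that there are finitely many curves of a given genus $g\geq2$ with good reduction outside a given finite set of primes. Nothing of the sort holds over $\Qbar$, but Habegger and Pazuki discovered that complex multiplication can take the place of the fixed ground field.

\begin{thm}[{\cite[Thm.~1.1]{HP17}}]\label{thm:HP}
Let $F$ be a real quadratic field. Only finitely many genus $2$ curves $C$ over $\Qbar$ have potentially good reduction everywhere and are such that $\End(\Jac(C))$ is the maximal order of a cyclic quartic CM field containing $F$.
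\end{thm}

Frey, Le Fourn and Lorenzo Garc\'ia \cite{FLL23} made this theorem explicit under the Generalized Riemann Hypothesis (GRH).

At the end of their introduction, Habegger and Pazuki ask whether the CM curves of genus $3$ with potentially good reduction everywhere are non-dense in moduli, or even finite in number. They suggest fixing the real cubic subfield as an easier variant, and they ask the same question for good reduction outside a finite set of primes, possibly under further conditions. As is pointed out in \cite{FLL23}, the genus $2$ method does not carry over. In $\mathcal{A}_2$ the decomposable abelian varieties form the divisor of a modular form, and this ties bad reduction to the Faltings height. In $\mathcal{A}_3$ they form a locus of codimension two. The known results in genus $3$ bound the bad primes from above, or determine them for a given field \cite{BCL15,KLL20,IKL23}. They do not show that bad primes must exist.

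We say that a rational prime $\ell$ is \emph{bad} for a curve $C$ over $\Qbar$ if $C$ fails to have potentially good reduction at some place above $\ell$. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $C$ be a curve of genus $3$ over $\Qbar$ whose jacobian is simple and has complex multiplication, and let $\Delta$ be the absolute value of the discriminant of $\End(\Jac(C))$. If $C$ has at most $s$ bad primes, then
\[
\log\Delta\leq c\,(\log(2+s))^4 .
\]
\end{thm}

\begin{cor}\label{cor:main}
Let $S$ be a finite set of primes. Up to isomorphism, there are only finitely many curves of genus $3$ over $\Qbar$ with simple CM jacobian and potentially good reduction outside $S$.
\end{cor}

In contrast with Theorem \ref{thm:HP}, the real subfield is not fixed, the CM field need not be Galois, the order need not be maximal and $S$ need not be empty. The corollary becomes false for $S=\{2\}$ if the word ``simple'' is removed, see Section \ref{sec:examples}. Apart from this example, we do not treat non-simple jacobians.

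We can also say which primes are bad. Let $A$ be a simple CM abelian variety, let $\Ocal=\End(A)$ and $\Delta=|\operatorname{disc}\Ocal|$, and let $L$ be the Galois closure of $\Ocal\otimes\Q$. We call a prime $\ell$ \emph{superspecial} for $A$ if $\ell\nmid\Delta$ and its Frobenius in $\Gal(L/\Q)$ is complex conjugation.

\begin{thm}\label{thm:which}
There is an absolute constant $c$ such that, for $C$ and $\Delta$ as in Theorem \ref{thm:main}, every superspecial prime $\ell$ for $\Jac(C)$ with $c(\log\ell)^4<\log\Delta$ is bad for $C$.
\end{thm}

Most of the proof works in any dimension, and it gives the following statement. Recall that a simple CM abelian variety of dimension $g$ is \emph{nondegenerate} if its Mumford--Tate group has dimension $g+1$. This is automatic for $g\leq3$ \cite{Rib80}.

\begin{thm}\label{thm:surj}
For every $g\geq2$ there is a constant $c(g)$ with the following property. Let $A$ be a nondegenerate principally polarised CM abelian variety of dimension $g$ over $\Qbar$, and let $\mathfrak l$ be a place of $\Qbar$ above a superspecial prime $\ell$. Suppose that every element of $\Ocal\setminus\Z$ has a complex embedding of modulus greater than
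\[
\exp\big(c(g)\,(\log(\ell\log\Delta))^2\big).
\]
Then every principally polarised superspecial abelian variety of dimension $g$ over $\overline{\F}_\ell$ is the reduction at $\mathfrak l$ of a Galois conjugate of $A$.
\end{thm}

For elliptic curves, surjectivity of the reduction map follows from Michel's subconvexity theorem \cite{Mic04}. The closest earlier result for curves is that of Goren and Lauter \cite{GL06}. They show that a fixed prime is bad for some genus $2$ curve with CM by $K$, for suitable quartic fields $K$ of large discriminant over a fixed real quadratic field.

The idea of our proof is as follows. The reductions of the conjugates of $A$ correspond to quaternionic hermitian lattices, and a generator of the CM field acts on each of them by an integer matrix. The Galois orbit is stable under a Hecke element at every split prime $p$. If the orbit misses a class of lattices, then expansion of Hecke graphs forces many of the matrices into few residue classes modulo $p$, for many $p$. Such a set of matrices concentrates on a hypersurface of small degree. In turn, a subvariety carrying a large part of the orbit is stabilised by many rational elements, and these produce a subfield of the CM field with a small generator. We then start again inside the centraliser of this subfield. In genus $3$ the intermediate cases are Hilbert modular threefolds and Picard modular surfaces, and we show that they always provide a decomposable class.

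Several ingredients have a known origin. The use of expansion at split primes goes back to Linnik, in the form given by Ellenberg, Michel and Venkatesh \cite{EMV13}. The passage from few residue classes to a hypersurface is due to Walsh \cite{Wal14}, and Lemma \ref{lem:walsh} is a version of his argument. Intersecting a subvariety with its Hecke translates is modelled on Edixhoven's approach to the Andr\'e--Oort conjecture \cite{Edi98}. We also use Tsimerman's lower bound for Galois orbits and property $(\tau)$, both recalled below.

Finally, we need small primes with prescribed splitting, which come from the following result.

\begin{thm}[{\cite[Thm.~17.1]{Liu26}, extending \cite{OAI26}}]\label{thm:QRH}
There is an absolute constant $\sigma_0<1$ such that no Dedekind zeta function of a number field vanishes in the half-plane $\operatorname{Re}s>\sigma_0$.
\end{thm}

The two references are recent preprints, and we use them as a black box. They enter only through Lemma \ref{lem:primes}. A reader who prefers not to depend on them may read our theorems as conditional on GRH, which is the hypothesis made in \cite{FLL23}.

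Section \ref{sec:setup} contains the notation and the translation into lattices. In Section \ref{sec:closing} we show that concentration on a subvariety forces a small subfield, and in Section \ref{sec:missing} that a missing class forces concentration. Section \ref{sec:elliptic} constructs the decomposable classes in genus $3$. The theorems are proved in Section \ref{sec:main}, and Section \ref{sec:examples} gives two examples.

\section{Set-up}\label{sec:setup}

The following notation is used throughout.

\begin{itemize}
\item $g\geq2$ is an integer. The constants $c_i$, and those implied by $\ll$ and $O(\cdot)$, depend only on $g$.
\item $A$ is a nondegenerate principally polarised CM abelian variety of dimension $g$ over $\Qbar\subset\C$. We put $\Ocal=\End(A)$, $\Delta=|\operatorname{disc}\Ocal|$ and $K=\Ocal\otimes\Q$. Note that $\log\Delta\geq2$.
\item $F$ is the maximal real subfield of $K$, $L\subset\Qbar$ is the Galois closure of $K$, and $\Phi$ is the CM type.
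\item $T$ is the $\Q$-torus of elements $x\in K^\times$ with $x\bar x\in\mathbb{G}_m$.
\item $\epsilon\in K\otimes L$ is the idempotent with support $\Phi$, and $\mu(z)=z\epsilon+(1-\epsilon)$ is the associated cocharacter of $T_L$. Nondegeneracy means that the Galois conjugates of $\mu$ generate $T$.
\item A prime $p$ is \emph{split} if $p\nmid\Delta$ and $p$ splits completely in $L$.
\item $\ell$ is a superspecial prime for $A$, and $\mathfrak l$ is a place of $\Qbar$ above it.
\item For $x\in K$, $\|x\|$ is the largest modulus of a complex embedding of $x$. The \emph{height} $\hgt(E)$ of a subfield $E\subseteq K$ is the minimum of $\|x\|$ over the nonzero $x\in\Ocal$ with $\Q(x)=E$.
\item $\theta\in\Ocal$ is a generator of $K$ with $\|\theta\|=\hgt(K)$.
\end{itemize}

Since $K$ has $O(1)$ subfields, any $\Q$-basis of a subfield $E$ has a nonzero integer linear combination with coefficients $O(1)$ that generates $E$. Together with Minkowski's second theorem and the inclusion $\Z[\theta]\subseteq\Ocal$, this gives
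\begin{equation}\label{eq:htK}
\hgt(K)\ll\Delta^{1/2},\qquad \Delta\leq(2\hgt(K))^{4g^2}.
\end{equation}
We will often use Minkowski's theorem that the order of a finite subgroup of $\GL_n(\Q)$ is bounded in terms of $n$.

\subsection{Small primes}

The next lemma is a standard consequence of a zero-free half-plane. See \cite{FSW26} for a general Chebotarev theorem of this kind.

\begin{lem}\label{lem:primes}
There is a constant $c_1$ such that for $x\geq(\log\Delta)^{c_1}$ the interval $(x,2x]$ contains at least $x/(c_1\log x)$ split primes and at least $x/(c_1\log x)$ superspecial primes.
\end{lem}

\begin{proof}
The maximal real subfield $L^+$ of $L$ is Galois over $\Q$. A prime not dividing $\Delta$ is superspecial exactly when it splits completely in $L^+$ but not in $L$. Let $L'$ be $L$ or $L^+$. Its degree is $O(1)$ and the logarithm of its discriminant is $O(\log\Delta)$.

Fix a nonzero smooth function $\phi\geq0$ supported in $[1,2]$. By the explicit formula and Theorem \ref{thm:QRH}, the sum of $\log(N\mathfrak p)\phi(N\mathfrak p^j/x)$ over the prime powers $\mathfrak p^j$ of $L'$ equals $x\int\phi+O(x^{\sigma_0}\log\Delta)$. Discard the terms in which $N\mathfrak p^j$ is not a prime number or divides $\Delta$. Summing over the $p\nmid\Delta$ that split completely in $L'$, we get
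\[
\sum_p\phi(p/x)\log p=\frac{x\int\phi}{[L':\Q]}+O\big(x^{\sigma_0}\log\Delta+x^{1/2}(\log x)^2\big).
\]
Since $[L:\Q]=2[L^+:\Q]$, both assertions follow.
\end{proof}

\subsection{Reduction and hermitian lattices}

Let $\widetilde A$ be the reduction of $A$ at $\mathfrak l$. As $\ell\nmid\Delta$, its covariant Dieudonn\'e module $\mathbb D$ is a direct sum of rank one pieces $\mathbb D_\sigma$, indexed by the embeddings $\sigma$ of $K$. Because $\ell$ is superspecial, the Verschiebung $\mathsf V$ maps $\mathbb D_\sigma$ into $\mathbb D_{\bar\sigma}$. Exactly one of $\sigma,\bar\sigma$ occurs in $\mathbb D/\mathsf V\mathbb D=\Lie\widetilde A$, so $\mathsf V^2\mathbb D=\ell\mathbb D$. Hence $\widetilde A$ has $a$-number $g$. By theorems of Oort and Deligne (see \cite{Oor75,IKO86}), the underlying abelian variety is isomorphic to $\Ecal^g$ for any supersingular elliptic curve $\Ecal$ over $\overline\F_\ell$.

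We fix such a curve $\Ecal$. The choice is irrelevant until Section \ref{sec:elliptic}. Put
\[
R=\End(\Ecal),\qquad B=R\otimes\Q,\qquad \Lambda=\Hom(\Ecal,\widetilde A),\qquad V=\Lambda\otimes\Q .
\]
Then $\Lambda$ is a free right $R$-module of rank $g$. It carries the positive definite unimodular hermitian form $\langle x,y\rangle=x^\dagger y\in R$, where $x^\dagger$ is the dual of $x$ for the principal polarisations. The same construction attaches a lattice to every principally polarised superspecial variety of dimension $g$, and the isometry class of the lattice determines the polarised variety. For a prime $q\neq\ell$ we have
\begin{equation}\label{eq:tate}
\Lambda_q:=\Lambda\otimes\Z_q=\Hom(T_q\Ecal,T_qA).
\end{equation}
The field $K$ embeds in $\End_B(V)$, and the adjoint of $x\in K$ is $\bar x$. By \eqref{eq:tate} and the maximality of $\Ocal$ at $\ell$, we have $K\cap\End(\Lambda)=\Ocal$.

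Let $G$ be the $\Q$-group of $B$-linear similitudes of $V$, with multiplier $\nu$. It is a form of $\GSp_{2g}$, and the centraliser of $\theta$ in $G$ is the maximal torus $T$. For $h\in G(\Af)$ let $\nu_h$ be the positive rational number with $\nu(h)\in\nu_h\widehat\Z^\times$. We equip the lattice $h\Lambda\subset V$ with the unimodular form $\nu_h^{-1}\langle\cdot,\cdot\rangle$. Two such lattices are then isometric exactly when they lie in the same $G(\Q)$-orbit.

Let $U\subset G(\Af)$ be the stabiliser of $\Lambda$, and let $U_T=U\cap T(\Af)$. Let $r=N_{L/\Q}\circ\mu$ be the reflex norm, which maps the finite ideles of $L$ to $T(\Af)$. We define
\[
\Tcal=T(\Q)\cdot\operatorname{im}(r)\cdot U_T,\qquad \Ccal=\Tcal/T(\Q)U_T .
\]
The group $\Ccal$ is finite and abelian. We refer to the set of lattices $\Tcal\Lambda$ as \emph{the orbit}.

\begin{lem}\label{lem:orbit}
Every lattice in the orbit is isometric to the lattice attached to the reduction at $\mathfrak l$ of a Galois conjugate of $A$. Moreover, $\Delta\ll(\#\Ccal)^{O(1)}$.
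\end{lem}

\begin{proof}
Let $s$ be a finite idele of $L$, and let $\sigma\in\Gal(\Qbar/L)$ lift its suitably normalised Artin symbol. Every $\sigma$ arises in this way. The main theorem of complex multiplication \cite[Thm.~5.15]{Shi71} gives a $K$-linear quasi-isogeny $f:A^\sigma\to A$ which respects the polarisations up to a positive rational factor and maps the full Tate module $\widehat TA^\sigma$ onto $r(s)\widehat TA$.

Multiplying $s$ by an element of $L^\times$, we may assume that it is a unit above $\ell$. Then $f$ and its reduction are prime-to-$\ell$ quasi-isogenies. By \eqref{eq:tate}, the reduction of $f$ identifies the lattice attached to $A^\sigma$ with $r(s)\Lambda$. This is the first assertion.

The existence of $f$ also shows that the polarised variety $A^\sigma$ depends only on the class of $r(s)$ in $\Ccal$. So $A$ has at most $[L:\Q]\#\Ccal$ conjugates. By Tsimerman's theorem (\cite[Thm.~1.1]{Tsi12} for $g\leq6$, and \cite[Sec.~5]{Tsi18} in general), the number of conjugates is $\gg\Delta^{b}$ for some $b=b(g)>0$.
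\end{proof}

\subsection{Coordinates and Hecke elements}\label{subsec:coord}

On a lattice $h\Lambda$, the bilinear form $\nu_h^{-1}\trd\langle x,y\rangle$ is integral and positive definite, of rank $4g$ and determinant $\ell^{2g}$. By reduction theory there is a $\Z$-basis for which the Gram matrix and its inverse have entries at most $\ell^{O(1)}$. \emph{Coordinates on} $h\Lambda$ will always refer to such a basis.

In these coordinates, the largest entry of an endomorphism of $V\otimes\C$ and its operator norm agree up to a factor $\ell^{O(1)}$. The operator norm of $x\in K$ is $\|x\|$, that of $\gamma\in G(\Q)$ is $\nu(\gamma)^{1/2}$, and conjugation by $G(\Q)$ preserves operator norms. We also fix a $\Z$-basis of $R$ whose elements have norm at most $\ell^{O(1)}$.

For each split prime $p$ we choose a prime $\mathfrak p$ of $L$ above it, so that $L_{\mathfrak p}=\Q_p$, and we put
\[
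t_p=\mu(p)\in T(\Q_p)\subset T(\Af).
\]
This element lies in the image of $r$. Since $\Ocal\otimes\Z_p\cong\Z_p^{2g}$, the module $T_pA$ has a symplectic basis of eigenvectors for $K$. Such a basis identifies $G_{\Q_p}$ with $\GSp_{2g}$, the $p$-component of $U$ with $\GSp_{2g}(\Z_p)$, the torus $T$ with the diagonal torus, and $t_p$ with $\operatorname{diag}(p,\dots,p,1,\dots,1)$. In particular
\begin{equation}\label{eq:tp}
\nu(t_p)=p\quad\text{and}\quad p\Lambda'\subset t_p\Lambda'\subset\Lambda'\quad\text{for all }\Lambda'\in\Tcal\Lambda .
\end{equation}

\subsection{Intermediate groups}

For a subfield $E\subseteq K$, let $G_E$ be its centraliser in $G$. This is a connected reductive group containing $T$. Let $G_E'$ be its derived group, let $\mathfrak g_E$ be its Lie algebra, and put
\[
d_E=\dim G_E-\dim T .
\]
Let $m=[K:E]$. If $E$ is totally real, then $G'_E$ is the restriction of scalars from $E$ of a form of $\Sp_m$, and $d_E=gm$. If $E$ is a CM field, then $G'_E$ is the restriction of scalars from $E\cap F$ of a form of $\SL_m$, and $d_E=g(m-1)$. So for $E\neq K$ the group $G'_E$ is simply connected and $\Q$-almost simple, and $G'_E(\R)$ is compact.

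At a split prime $p$, the group $G_E$ is a standard block subgroup of $\GSp_{2g}$ in the basis above, and
\begin{equation}\label{eq:GZp}
G_E(\Z_p)=G'_E(\Z_p)\,T(\Z_p).
\end{equation}

\begin{lem}\label{lem:lie}
Every $\Q$-subalgebra $\mathfrak m$ of $\Lie G$ containing $\mathfrak t=\Lie T$ equals $\mathfrak g_E$ for some subfield $E\subseteq K$.
\end{lem}

\begin{proof}
View the embeddings of $K$ as characters of $T$, written additively. The roots of $G$ are the differences $\sigma-\sigma'$ of distinct embeddings, and those of $G_E$ are the ones with $\sigma|_E=\sigma'|_E$. The algebra $\mathfrak m\otimes\C$ is the sum of $\mathfrak t\otimes\C$ and of the root spaces for a Galois stable set $\Psi$ of roots.

Write $\sigma\sim\sigma'$ if $\sigma-\sigma'\in\Psi\cup\{0\}$. This relation is symmetric, because complex conjugation acts on roots by $-1$. It is transitive, because the bracket of two root spaces is the root space of the sum whenever the sum is a root. A Galois invariant equivalence relation on the embeddings of $K$ is the relation of agreeing on some subfield $E$. For this subfield, $\mathfrak m=\mathfrak g_E$.
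\end{proof}

\section{From concentration on a subvariety to a small subfield}\label{sec:closing}

For a lattice $\Lambda'$ in the orbit we put
\[
\Omega(\Lambda')=\{\beta^{-1}\theta\beta\;:\;\beta\in G(\Q),\ \beta\Lambda'\in\Tcal\Lambda\}.
\]
In coordinates on $\Lambda'$, this is a set of integer matrices, with entries at most $(\ell\Delta)^{O(1)}$ by \eqref{eq:htK}. An element $v=\beta^{-1}\theta\beta$ determines $\beta$ up to left multiplication by $T(\Q)$. So it determines the class $[v]\in\Ccal$ of any $t\in\Tcal$ with $\beta\Lambda'=t\Lambda$. Two elements with the same class are conjugate under the finite isometry group of $\Lambda'$. Hence the fibres of $v\mapsto[v]$ have $O(1)$ elements.

\begin{defi}
The orbit is \emph{$(d,M)$-concentrated} if there are a lattice $\Lambda'\in\Tcal\Lambda$ and an irreducible closed subvariety $Z$ of the affine space $\End_\Q(V)\otimes\C$ such that
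\[
\dim Z\leq d,\qquad \deg Z\leq M,\qquad \#(Z\cap\Omega(\Lambda'))\geq\#\Ccal/M .
\]
\end{defi}

This section is devoted to the following result.

\begin{prop}\label{prop:closing}
Let $M\geq\ell\log\Delta$. If the orbit is $(d,M)$-concentrated, then $K$ has a subfield $E$ with $d_E\leq d$ and $\hgt(E)\leq M^{O(1)}$.
\end{prop}

The proof produces rational elements of the following kind.

\begin{defi}
A \emph{$P$-family} is a family $(\beta_p)_{p\in\Fcal}$ of elements of $G(\Q)$, indexed by a set $\Fcal$ of split primes $p\leq P$, such that for some $\Lambda_0\in\Tcal\Lambda$ the lattice $\beta_p^{-1}t_p\Lambda_0$ does not depend on $p$. Its \emph{group} $\Gamma$ is generated by the elements $\beta_p\beta_q^{-1}$ with $p,q\in\Fcal$.
\end{defi}

\subsection{The group of a large family}

\begin{lem}\label{lem:invariants}
There is a constant $c_2$ such that the group $\Gamma$ of any $P$-family with $\#\Fcal\geq c_2\log(\ell\Delta P)$ has the following properties.
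\begin{enumerate}
\item Every subspace of $\End_\Q(V)$ that is stable under conjugation by $\Gamma$ is stable under conjugation by $T$.
\item The commutant of $\Gamma$ in $\End_B(V)$ is a subfield $E\subseteq K$ with $\hgt(E)\leq(\ell P)^{O(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $q\in\Fcal$ and use coordinates on $\Lambda_1=t_q\Lambda_0$. The elements $\gamma_p=\beta_p\beta_q^{-1}$ with $p\neq q$ generate $\Gamma$ and satisfy
\begin{equation}\label{eq:gammap}
\gamma_p\Lambda_1=t_pt_q^{-1}\Lambda_1 .
\end{equation}
By \eqref{eq:tp} we have $\nu(\gamma_p)=p/q$, and both $q\gamma_p$ and $p\gamma_p^{-1}$ are integer matrices with entries at most $(\ell P)^{O(1)}$.

Let $G$ act in the natural way on $W=\End_\Q(\End_\Q(V))$, and let $W_\Z$ be the lattice in $W$ defined by $\Lambda_1$. We claim that every $\Gamma$-fixed vector of $W$ is fixed by $T$. By Cramer's rule, the space of $\Gamma$-fixed vectors is spanned by vectors $w\in W_\Z$ with entries at most $(\ell P)^{O(1)}$. It suffices to treat such a $w$. Write
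\[
w=\sum_{i=-2}^2w_i,\qquad w_i\in W\otimes L,\qquad \mu(z)w_i=z^iw_i .
\]
The entries of $w_i$ are given by universal integer polynomials, linear in the entries of $w$ and of degree at most $4$ in those of $\epsilon$.

If $(b_j)$ is a basis of $\Ocal$ and $(b_j^*)$ is the dual basis for the trace, then $\epsilon=\sum_{\sigma\in\Phi}\sum_jb_j^*\otimes\sigma(b_j)$. So $\Delta\epsilon$ has entries in $\Ocal_L$. Every Galois conjugate of $\epsilon$ is an orthogonal projection of $V\otimes\C$, and so has entries at most $\ell^{O(1)}$. Therefore the entries of $\Delta^4w_i$ lie in $\Ocal_L$ and have norm at most $(\ell\Delta P)^{O(1)}$.

Let $p\in\Fcal\setminus\{q\}$. By \eqref{eq:gammap} we have $w=\gamma_pw\in t_p(W_\Z\otimes\Z_p)$. As $\epsilon$ is integral at $\mathfrak p$, the lattice $W_\Z\otimes\Z_p$ is the direct sum of its weight spaces for $\mu$. It follows that $w_1\equiv w_2\equiv0\pmod{\mathfrak p}$. Thus the norm of each entry of $\Delta^4w_1$ and $\Delta^4w_2$ is divisible by $\#\Fcal-1$ distinct primes. If $c_2$ is large enough, this forces $w_1=w_2=0$.

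Complex conjugation on $L$ sends $\epsilon$ to $1-\epsilon$, and hence $w_i$ to $w_{-i}$. So $w=w_0$ is fixed by $\mu$. Being rational, it is fixed by all the conjugates of $\mu$, and so by $T$. This proves the claim.

For (1), note that $\End_\Q(V)$ has a rational positive definite form invariant under $G(\Q)$, namely $\Tr(xy^*)$ with $y^*$ the adjoint of $y$. We apply the claim to the orthogonal projection onto the given subspace.

For (2), let $e\in\End_B(V)$ commute with $\Gamma$. Applying the claim to left multiplication by $e$, we see that $e$ commutes with $T$, so $e\in K$. The commutant is therefore a subfield $E$ of $K$. Inside $\End_\Q(V)$ it is defined by commutation with the $q\gamma_p$ and with the fixed basis of $R$. By Cramer's rule it has a basis of integer matrices with entries at most $(\ell P)^{O(1)}$. These lie in $K\cap\End(\Lambda_1)=\Ocal$, and the bound for $\hgt(E)$ follows.
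\end{proof}

\begin{lem}\label{lem:dimension}
There is a constant $c_3$ with the following property. Let $\Gamma$ be the group of a $P$-family with $\#\Fcal\geq c_3\log(\ell\Delta P)$, and let $H\subseteq G$ be its Zariski closure. Then there is a subfield $E\subseteq K$ with $\hgt(E)\leq(\ell P)^{O(1)}$ such that the $H$-conjugacy class of $\theta$ has dimension at least $d_E$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:invariants}(1), $\mathfrak h=\Lie H$ is stable under $T$. So $\mathfrak h+\mathfrak t$ is a Lie algebra, and by Lemma \ref{lem:lie} it equals $\mathfrak g_{E_1}$ for some subfield $E_1$. The $H$-conjugacy class of $\theta$ has dimension $\dim\mathfrak h/(\mathfrak h\cap\mathfrak t)=d_{E_1}$.

Let $\mathfrak z$ be the commutant of $\mathfrak h$ in $\End_B(V)$. It contains $E_1$. The group $H$ acts on $\mathfrak z$ by conjugation, and its identity component acts trivially. So the image of $\Gamma$ in $\GL(\mathfrak z)$ is finite, and hence of order $O(1)$. Fix $q\in\Fcal$. There is a subset $\Fcal'\subseteq\Fcal$ with $\#\Fcal'\gg\#\Fcal$ such that all the $\beta_p\beta_q^{-1}$ with $p\in\Fcal'$ act on $\mathfrak z$ in the same way. The group of the subfamily indexed by $\Fcal'$ then commutes with $\mathfrak z$.

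If $c_3$ is large enough, Lemma \ref{lem:invariants}(2) applies to this subfamily. It gives a subfield $E\supseteq\mathfrak z\supseteq E_1$ of height at most $(\ell P)^{O(1)}$, and $d_E\leq d_{E_1}$.
\end{proof}

\subsection{Descent on the dimension}

\begin{proof}[Proof of Proposition \ref{prop:closing}]
We may assume $d\leq16g^2$, and we argue by induction on $d$. If $d=0$, then $\#\Ccal\leq M$. By Lemma \ref{lem:orbit} and \eqref{eq:htK} we can take $E=K$.

Let $d\geq1$, and let $\Lambda'$ and $Z$ be as in the definition. Put $P=M^{a}$, where $a$ is a sufficiently large constant depending on $g$. By Lemma \ref{lem:primes} there are at least $M^{a/2}$ split primes up to $P$. Consider the set
\[
\mathcal B=\{\gamma\in G(\Q)\;:\;\gamma\Lambda'\subseteq\Lambda',\ \nu(\gamma)\leq P^2,\ \gamma^{-1}Z\gamma\neq Z\}.
\]
It has at most $M^{O(1)}$ elements. For $\gamma\in\mathcal B$, the components of $Z\cap\gamma^{-1}Z\gamma$ have dimension at most $d-1$, and by B\'ezout's inequality the sum of their degrees is at most $M^2$. If all these intersections together contain at least half of $Z\cap\Omega(\Lambda')$, then the orbit is $(d-1,M^{O(1)})$-concentrated and we conclude by induction.

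Otherwise, let $\Omega^*$ be the set of points of $Z\cap\Omega(\Lambda')$ that lie in none of these intersections. Their classes form a subset $\Ccal^*\subseteq\Ccal$ of density $\gg1/M$. By averaging over $\Ccal$, we find $t\in\Tcal$ such that
\[
\Fcal=\{p\leq P\text{ split}\;:\;\text{the class of }tt_p\text{ lies in }\Ccal^*\}
\]
has $\gg M^{a/2-1}$ elements. As $\log(\ell\Delta P)\leq(a+2)M$, we have $\#\Fcal\geq c_3\log(\ell\Delta P)$ when $a$ is large enough.

Put $\Lambda_0=t\Lambda$. For each $p\in\Fcal$ we can choose $\beta_p\in G(\Q)$ with
\[
\beta_p\Lambda'=t_p\Lambda_0\qquad\text{and}\qquad v_p:=\beta_p^{-1}\theta\beta_p\in\Omega^* .
\]
This is a $P$-family. Let $p,q\in\Fcal$ and $\gamma=q\beta_q^{-1}\beta_p$. By \eqref{eq:tp} we have $\gamma\Lambda'\subseteq\Lambda'$ and $\nu(\gamma)=pq$. Moreover $v_p=\gamma^{-1}v_q\gamma$ lies in $Z\cap\gamma^{-1}Z\gamma$. Since $v_p\in\Omega^*$, the element $\gamma$ is not in $\mathcal B$, so $\gamma^{-1}Z\gamma=Z$.

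This says that $Z_0=\beta_pZ\beta_p^{-1}$ does not depend on $p$. The variety $Z_0$ contains $\theta$. It is stable under conjugation by the group of the family, and hence by its Zariski closure. Lemma \ref{lem:dimension} now gives a subfield $E$ with $\hgt(E)\leq M^{O(1)}$ and $d_E\leq\dim Z_0\leq d$.
\end{proof}

\section{From a missing class to concentration on a subvariety}\label{sec:missing}

\begin{prop}\label{prop:missing}
Let $E\neq K$ be a subfield and let $M\geq\max\{\ell\log\Delta,\hgt(E)\}$. Suppose that for some $s\in G'_E(\Af)$ the lattice $s\Lambda$ is not isometric to any lattice in the orbit. Then the orbit is $(d_E-1,M')$-concentrated for some $M'$ with $\log M'\ll(\log M)^2$.
\end{prop}

We keep $E$ and $M$ fixed in this section. The proof has three steps.
\begin{itemize}
\item[$(a)$] By raising the level at $O(\log M)$ primes, we make the orbit occupy a very small part of the space of lattices.
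\item[$(b)$] By expansion, a small set contains few Hecke neighbours of its own points. This confines a large part of some $\Omega(\Lambda')$ to few residue classes modulo many primes.
\item[$(c)$] A set confined in this way concentrates on a hypersurface.
\end{itemize}

\subsection{Expansion}

Put $U_E=U\cap G_E(\Af)$ and $Y=G_E(\Q)\backslash G_E(\Af)$.

\begin{lem}\label{lem:classnumber}
The set $Y/U_E$ has at most $M^{O(1)}$ elements.
\end{lem}

\begin{proof}
Let $e\in\Ocal$ generate $E$, with $\|e\|\leq M$. For $h\in G_E(\Af)$, choose coordinates on $h\Lambda$. Record the Gram matrix, the matrices of the fixed basis of $R$, and the matrix of $e$. These are integer matrices with entries at most $M^{O(1)}$. If $h$ and $h'$ give the same matrices, then the linear map matching the two bases is an element of $G_E(\Q)$ taking $h\Lambda$ to $h'\Lambda$.
\end{proof}

The quotient $\Pi=G_E(\Af)/G_E(\Q)G'_E(\Af)U_E$ is therefore an abelian group of order at most $M^{O(1)}$. For $\pi\in\Pi$, let $Y_\pi\subseteq Y$ be the fibre over $\pi$. We normalise the invariant measure on $Y$ by $\vol(Y_\pi)=1$. The volume of a $U_E$-orbit in $Y$ is inversely proportional to the order of its stabiliser, which is a finite subgroup of $\GL_{4g}(\Z)$. By Lemma \ref{lem:classnumber},
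\begin{equation}\label{eq:volume}
\text{every $U_E$-orbit in $Y$ has volume at least }M^{-O(1)}.
\end{equation}

If $N$ is a product of distinct split primes, let $U_N\subseteq U_E$ be the subgroup of elements that are diagonal modulo $p$ for every $p\mid N$. It contains $U_T$, and its index is at most $N^{O(1)}$. By \eqref{eq:GZp} we have $G'_E(\Af)U_N=G'_E(\Af)U_E$. For a split prime $p\nmid N$, the shape of $t_p$ gives
\begin{equation}\label{eq:conj}
t_p^{-1}U_{Np}\,t_p\subseteq U_N\qquad\text{and}\qquad t_pU_{Np}\,t_p^{-1}\subseteq U_N .
\end{equation}

We use property $(\tau)$ in the following uniform form.

\begin{thm}[{\cite{Clo03}, see \cite[Sec.~3]{GMO08} and \cite[Sec.~4]{EMMV20}}]\label{thm:tau}
Let $G'$ be a simply connected $\Q$-almost simple group with $G'(\R)$ compact. Let $p$ be a prime at which $G'$ splits, and let $J\subset G'(\Q_p)$ be hyperspecial. If $f\in L^2(G'(\Q)\backslash G'(\Af))$ is fixed by $J$ and has mean zero, then
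\[
|(h\cdot f,f)|\leq C_0\,p^{-2\delta}\,\|f\|_2^2\qquad\text{for all }h\in G'(\Q_p)\setminus J,
\]
where $C_0$ and $\delta\in(0,1/2]$ depend only on $\dim G'$.
\end{thm}

The references bound the matrix coefficients of each simple factor of $G'(\Q_p)$. The statement for the product follows by decomposing into irreducible representations.

\begin{lem}\label{lem:mixing}
Let $p\nmid N$ be a split prime and let $\pi$ be the image of $t_p$ in $\Pi$. For all $U_N$-invariant sets $X\subseteq Y_1$ and $X'\subseteq Y_\pi$ we have
\[
\vol(Xt_p\cap X')\leq\vol(X)\vol(X')+O(p^{-\delta})\sqrt{\vol(X)\vol(X')},
\]
with $\delta\in(0,1/2]$ depending only on $g$.
\end{lem}

\begin{proof}
Put $f=1_{X'}-\vol(X')1_{Y_\pi}$, so that $\|f\|_2^2\leq\vol(X')$. With $(h\cdot f)(y)=f(yh)$, the left-hand side equals $\vol(X)\vol(X')+(t_p\cdot f,1_X)$. Let $\operatorname{pr}$ be the operator of averaging over $J=G'_E(\Z_p)$. It fixes $1_X$, so it is enough to show that
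\begin{equation}\label{eq:TT}
\|\operatorname{pr}(t_p\cdot f)\|_2^2=\int_J(t_p^{-1}ut_p\cdot f,f)\,du\ll p^{-2\delta}\|f\|_2^2 .
\end{equation}

The cocharacter $\mu$ is not central in $G_E$, since otherwise $T$ would be. So some root of $G_E$ takes the value $p$ on $t_p$. Hence the $u\in J$ with $t_p^{-1}ut_p\in J$ form a subgroup of index at least $p$, and they contribute at most $p^{-1}\|f\|_2^2$.

For the other $u$, put $h=t_p^{-1}ut_p\in G'_E(\Q_p)\setminus J$. For $y\in G_E(\Af)$, define a function on the probability space $G'_E(\Q)\backslash G'_E(\Af)$ by $f_y(x)=f(xy)$. By uniqueness of the invariant measure, averaging a function over $x$ in this way does not change its integral over $Y$.

As a function of $y$, the mean of $f_y$ is left invariant under $G_E(\Q)G'_E(\Af)$ and right invariant under $U_N$. So it is constant on $Y_\pi$. It vanishes outside $Y_\pi$ and has integral zero, so it is identically zero. Also $f_y$ is fixed by the hyperspecial subgroup $yJy^{-1}$. Theorem \ref{thm:tau} gives
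\[
|(h\cdot f,f)|=\Big|\int_Y(yhy^{-1}\cdot f_y,f_y)\,dy\Big|\ll p^{-2\delta}\int_Y\|f_y\|_2^2\,dy=p^{-2\delta}\|f\|_2^2 .
\]
This proves \eqref{eq:TT}.
\end{proof}

\subsection{Sets that occupy few residue classes}

\begin{lem}[after Walsh \cite{Wal14}]\label{lem:walsh}
For every $d\geq1$ there is a constant $c(d)$ with the following property. Let $(x_a)_{a\in\Dcal}$ be a finite nonempty family of points of $\Z^d$ with entries bounded by $\mathcal H\geq2$. Let $\rho\geq1$ be an integer, and let $\Pcal$ be a finite set of primes greater than $P\geq 2$ such that
\[
\#\Pcal\cdot\log P\geq c(d)\,\rho^{1/d}\log\mathcal H .
\]
For $p\in\Pcal$, let $\Rcal_p\subseteq\F_p^d$ have at most $\rho$ elements. Suppose that $x_a\bmod p$ lies in $\Rcal_p$ for at least a quarter of the pairs $(a,p)\in\Dcal\times\Pcal$. Then some nonzero polynomial of degree at most $c(d)\rho^{1/d}$ vanishes at $x_a$ for at least $\#\Dcal/16$ indices $a$.
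\end{lem}

\begin{proof}
Choose $a,a_1,\dots,a_{8\rho}\in\Dcal$ uniformly and independently. Suppose that a residue class modulo $p$ contains $x_a$ with probability $\xi$. Then it contains $x_a$ and none of the $x_{a_i}$ with probability $\xi(1-\xi)^{8\rho}\leq1/(8\rho)$. Sum this over $\Rcal_p$ and average over $p$. We find that the $a_i$ can be fixed so that, for at least an eighth of the pairs $(a,p)$, the point $x_a$ is congruent modulo $p$ to one of the $x_{a_i}$. Then at least $\#\Dcal/16$ indices $a$ have this property for at least $\#\Pcal/16$ primes.

Let $D=\lceil(16\rho)^{1/d}\rceil$. There are at least $16\rho$ monomials of degree less than $D$ in each variable. By Siegel's lemma, a nonzero integer combination $f$ of them, with coefficients at most $D^d\mathcal H^{dD}$, vanishes at all the $x_{a_i}$. For every $a$ we have $|f(x_a)|\leq D^{2d}\mathcal H^{2dD}\leq\mathcal H^{4dD}$. For the indices $a$ found above, $f(x_a)$ is divisible by an integer larger than $P^{\#\Pcal/16}$. If $c(d)$ is large enough, it follows that $f(x_a)=0$.
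\end{proof}

\subsection{Proof of Proposition \ref{prop:missing}}

Put
\[
P=M^{b},\qquad\lambda=P^{-\delta/2},
\]
where $b$ is a sufficiently large constant depending on $g$. Until the last paragraph of the proof, the implied constants do not depend on $b$. For $p>P$, the factor $O(p^{-\delta})$ in Lemma \ref{lem:mixing} is at most $\lambda$. By Lemma \ref{lem:primes} and the pigeonhole principle, there are $\pi\in\Pi$ and a set $\Pcal$ of split primes in $(P,2P]$ such that $t_p$ maps to $\pi$ for all $p\in\Pcal$, and
\begin{equation}\label{eq:manyprimes}
\#\Pcal\cdot\log P\geq P\,M^{-O(1)} .
\end{equation}

\emph{Step $(a)$.} Let $N$ be a product of distinct primes of $\Pcal$. Let $X_N^+$ and $X_N^-$ be the intersections of the image of $\Tcal U_N$ in $Y$ with $Y_1$ and with $Y_\pi$ respectively. Put
\[
m_N=\sqrt{\vol(X_N^+)\vol(X_N^-)} .
\]
By hypothesis, the $U_E$-orbit of $s$ lies in $Y_1\setminus X_1^+$. So \eqref{eq:volume} gives $m_1\leq1-\kappa$ with $\kappa\geq M^{-O(1)}$. We may assume that $\lambda\leq\kappa/4$.

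Let $p\in\Pcal$ with $p\nmid N$. Since $t_p\in\Tcal$, the inclusions \eqref{eq:conj} show that $\Tcal U_{Np}t_p^{\pm1}\subseteq\Tcal U_N$. Hence both $X_{Np}^+t_p$ and $X_{Np}^-$ are contained in $X_N^+t_p\cap X_N^-$. By Lemma \ref{lem:mixing},
\[
m_{Np}\leq m_N^2+\lambda m_N .
\]
While $m_N\geq1/2$, this gives $1-m_{Np}\geq\frac54(1-m_N)$. Once $m_N\leq1/2$, it gives $m_{Np}\leq\frac34m_N$. After $O(\log P)$ steps we reach an integer $N$ with $m_N\leq\lambda$ and
\begin{equation}\label{eq:sizeN}
\log N\ll(\log P)^2 .
\end{equation}
For large $b$ this uses fewer than half of the primes in $\Pcal$. We fix this $N$ and remove its prime factors from $\Pcal$, which does not affect \eqref{eq:manyprimes}. For all $p\in\Pcal$ and all $U_N$-invariant sets $X\subseteq X_N^+$ and $X'\subseteq X_N^-$, Lemma \ref{lem:mixing} now gives
\begin{equation}\label{eq:sparse}
\vol(Xt_p\cap X')\leq2\lambda\sqrt{\vol(X)\vol(X')} .
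\end{equation}

\emph{Step $(b)$.} Let $\Xcal^\pm$ be the finite set of $U_N$-orbits in $X_N^\pm$, and let $\Xcal$ be the formal disjoint union of these two \emph{sides}. Fix $p\in\Pcal$. Let $z\in\Xcal^\pm$, and consider a set of orbits on the opposite side, with union $X$. We call $\vol(zt_p^{\pm1}\cap X)/\vol(z)$ the \emph{degree} of $z$ into this set.

Every nonempty subset of $\Xcal$ has an element whose degree into the opposite side of the subset is at most $2\lambda$. Indeed, by \eqref{eq:sparse} this holds on average over the side of larger volume. Removing such elements one at a time, we obtain a total order $\prec_p$ on $\Xcal$ in which each $z$ has degree at most $2\lambda$ into the later elements of the opposite side.

Let $\Ccal^+$ and $\Ccal^-$ be the fibres of the homomorphism $\Ccal\to\Pi$ over $1$ and $\pi$, again regarded as disjoint. Multiplication by $t_p$ is a bijection between them, and $\#\Ccal^+\geq\#\Ccal/\#\Pi$. Since $U_T\subseteq U_N$, each $a\in\Ccal^\pm$ has a well-defined image $z(a)\in\Xcal^\pm$. We say that $a\in\Ccal^\pm$ is \emph{$p$-confined} if
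\[
z(a)\prec_pz(at_p^{\pm1}).
\]
For each $p$, exactly half of the elements of $\Ccal^+\sqcup\Ccal^-$ are $p$-confined.

The fibres of $a\mapsto z(a)$ with fewer than $\#\Ccal^+/(2\#\Xcal)$ elements cover at most a quarter of $\Ccal^+\sqcup\Ccal^-$. So there is a fibre $\Dcal\subseteq\Ccal^\pm$, over a point $z$, such that
\begin{equation}\label{eq:sizeD}
\#\Dcal\geq\frac{\#\Ccal}{2\,\#\Pi\,\#\Xcal}\geq\frac{\#\Ccal}{(MN)^{O(1)}}
\end{equation}
and such that $a$ is $p$-confined for at least a quarter of the pairs $(a,p)\in\Dcal\times\Pcal$.

Choose $y\in\Tcal$ representing $z$, and put $\Lambda'=y\Lambda$. For $a\in\Dcal$, write a representative of $a$ in $\Tcal$ as $\beta_ayu_a$, with $\beta_a\in G_E(\Q)$ and $u_a\in U_N$. This representative commutes with $\theta$, so
\begin{equation}\label{eq:va}
v_a:=\beta_a^{-1}\theta\beta_a=y\,u_a\theta u_a^{-1}\,y^{-1}.
\end{equation}
The element $v_a$ lies in $\Omega(\Lambda')$ and has class $a$. In particular the $v_a$ are distinct. By \eqref{eq:va}, the reduction modulo $p$ of $v_a\in\End(\Lambda')$ depends only on the image in $G_E(\F_p)/T(\F_p)$ of the $p$-component $u_{a,p}$.

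Let $\Sigma_p$ be the set of $u\in G_E(\Z_p)$ such that $yut_p^{\pm1}$ lies in an orbit of the opposite side that comes after $z$ for $\prec_p$. Its Haar measure is the degree of $z$ into these orbits, so it is at most $2\lambda$. By \eqref{eq:conj}, $\Sigma_p$ is the preimage of a subset of $G_E(\F_p)/T(\F_p)$, and this quotient has $O(p^{d_E})$ elements. If $a$ is $p$-confined, then $u_{a,p}\in\Sigma_p$. We conclude that the $v_a$ with $a$ $p$-confined occupy $O(\lambda P^{d_E})$ residue classes modulo $p$.

\emph{Step $(c)$.} Put $d=d_E\geq1$. All the $v_a$ lie on the Zariski closure $Z_E$ of the $G_E(\C)$-conjugacy class of $\theta$, which is irreducible of dimension $d$. Its degree is $O(1)$, because there are only $O(1)$ possibilities for $G_E(\C)$ up to conjugacy in $\GL_{4g}(\C)$.

In coordinates on $\Lambda'$, choose $d$ matrix entries that are algebraically independent on $Z_E$. Let $x_a\in\Z^d$ be the vector of these entries of $v_a$. We apply Lemma \ref{lem:walsh} with
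\[
\rho\ll\lambda P^d,\qquad\log\mathcal H\ll\log(\ell\Delta)\ll M .
\]
Here $\rho^{1/d}\log\mathcal H\ll P^{1-\delta/(2d)}M$. By \eqref{eq:manyprimes}, the hypothesis of the lemma holds when $b$ is large enough.

We now fix $b$. We obtain a polynomial of degree $O(P)$ that does not vanish identically on $Z_E$ but vanishes at $\#\Dcal/16$ or more of the $v_a$. The components of its zero locus in $Z_E$ have dimension $d-1$, and the sum of their degrees is $O(P)$. One of them contains $\gg\#\Dcal/P$ points of $\Omega(\Lambda')$. In view of \eqref{eq:sizeN} and \eqref{eq:sizeD}, the proposition follows. \qed

\section{Classes with an elliptic factor in genus 3}\label{sec:elliptic}

In this section $g=3$. The proper subfields of $K$ are $\Q$, the cubic field $F$, and possibly one imaginary quadratic field $k$. We have
\begin{equation}\label{eq:dims}
d_\Q=18,\qquad d_F=d_k=6,\qquad d_K=0 .
\end{equation}

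\begin{prop}\label{prop:elliptic}
The supersingular curve $\Ecal$ can be chosen so that, for every subfield $E\neq K$, there are $s\in G'_E(\Af)$ and $x\in s\Lambda$ with $\langle x,x\rangle=1$.
\end{prop}

Since $G'_F\subset G'_\Q$, it is enough to treat $E=F$ and $E=k$. In each case we look for a vector $x\in V$ with $\langle x,x\rangle=1$ such that
\begin{equation}\label{eq:local}
x\in G'_E(\Q_q)\Lambda_q\qquad\text{for every prime }q .
\end{equation}
As $x\in\Lambda_q$ for almost all $q$, this provides the element $s$. We write $I=H_1(A(\C),\Z)$, and $\psi$ for its Riemann form, which is unimodular.

\subsection{The real cubic subfield}

Here $\Ecal$ is arbitrary. Let $\psi_F$ be the $F$-bilinear alternating form on $I\otimes\Q$ with $\psi=\Tr_{F/\Q}\psi_F$.

\begin{lem}\label{lem:alpha}
There are $u,w\in I$ such that $\alpha=\psi_F(u,w)$ is totally positive and has trace $1$.
\end{lem}

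\begin{proof}
The complex structures on $I\otimes\R$ that commute with $F$ and are polarised by $\psi$ form a product of three upper half-planes inside the Siegel space of degree $3$. Its quotient by a neat arithmetic group of $F$-linear automorphisms of $(I,\psi)$ is a Hilbert modular threefold. The Baily--Borel compactification of this threefold adds finitely many points.

By Igusa \cite[Lem.~10 and 11]{Igu67}, the decomposable locus in degree $3$ is the common zero locus of the two Siegel modular forms $\chi_{18}$ and $\Sigma_{140}$. They restrict to Hilbert modular forms of parallel weight, and these extend to sections of ample line bundles on the compactification. Their common zero locus has dimension at least one, so it meets the interior.

Hence one of our complex structures $\jmath$ defines a decomposable threefold, and this threefold has an elliptic factor. Let $u,w\in I$ be a basis of the homology of this factor with $\psi(u,w)=1$. Then $w=au+b\jmath u$ for some real $a$ and $b\neq0$. For a real place $\sigma$ of $F$, the $\sigma$-component $u_\sigma$ of $u$ is nonzero, and $\sigma(\alpha)=b\,\psi(u_\sigma,\jmath u_\sigma)$. These three numbers are nonzero and have the same sign, and their sum is $1$.
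\end{proof}

Define $Q:V\to F$ by $\Tr_{F/\Q}(fQ(x))=\langle x,fx\rangle$ for all $f\in F$. The space $V$ has rank one over the totally definite quaternion algebra $B\otimes F$. After identifying the two, $Q$ is a totally positive multiple of the reduced norm, and $G'_F$ is the group of elements of norm one acting by left multiplication.

By the Hasse--Schilling norm theorem there is $x\in V$ with $Q(x)=\alpha$, and then $\langle x,x\rangle=1$. The group $G'_F(\Q_q)$ is transitive on the vectors of $V\otimes\Q_q$ at which $Q$ takes the value $\alpha$. So \eqref{eq:local} follows once we know that $\alpha\in Q(\Lambda_q)$ for all $q$.

Let $q\neq\ell$. Trivialise $\Z_q(1)$ so that the Weil pairing on $T_qA=I\otimes\Z_q$ becomes $\psi$, and let $e_1,e_2$ be a symplectic basis of $T_q\Ecal$. Under \eqref{eq:tate} we have $Q(y)=\psi_F(ye_1,ye_2)$. So the map $e_1\mapsto u$, $e_2\mapsto w$ gives the value $\alpha$.

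Let $q=\ell$. This prime splits completely in $F$, and each place $v$ of $F$ above it is inert in $K$. As $\Ocal$ is maximal at $\ell$, both $\alpha$ and the values of $Q$ on $\Lambda_\ell$ lie in $\Ocal_F\otimes\Z_\ell=\Z_\ell^3$. The lattice $\Lambda_\ell$ is the orthogonal sum of three nonzero unimodular lattices $\Lambda_v$.

If $Q$ were divisible by $\ell$ on $\Lambda_v$, then so would be $\trd\langle y,y'\rangle$ for all $y,y'\in\Lambda_v$. This is impossible, since $\trd(R\otimes\Z_\ell)=\Z_\ell$. So $Q$ takes a unit value on $\Lambda_v$. Multiplying on the left by units of $K_v$ and on the right by powers of a uniformiser of $R\otimes\Z_\ell$, we obtain every nonzero element of $\Z_\ell$. Thus $\alpha\in Q(\Lambda_\ell)$, and Proposition \ref{prop:elliptic} holds for $E=F$.

\subsection{The imaginary quadratic subfield}

Suppose that $K$ contains an imaginary quadratic field $k$. Put $\mathfrak o=\Ocal\cap k$, and fix a nonzero $\omega\in k$ with $\bar\omega=-\omega$.

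\begin{lem}\label{lem:plane}
For every prime $q$, the lattice $I_q=I\otimes\Z_q$ has an $\mathfrak o$-stable sublattice $\mathfrak a_q$ of rank two on which $\psi$ is unimodular.
\end{lem}

\begin{proof}
The ring $\mathfrak o_q=\mathfrak o\otimes\Z_q$ is the full ring of multipliers of $I_q$ in $k\otimes\Q_q$. Write $\mathfrak o_q=\Z_q[\eta]$. If $\psi(x,\eta x)$ is a unit for some $x\in I_q$, we take $\mathfrak a_q=\mathfrak o_qx$.

Otherwise the form $\psi(x,\eta y)$ is alternating modulo $q$. Then
\[
\psi(x,\eta y)\equiv\psi(\eta x,y)=\psi(x,\bar\eta y)\pmod q
\]
for all $x,y$, so $\eta-\bar\eta\in q\mathfrak o_q$. The characteristic polynomial of $\eta$ therefore has a double root modulo $q$. Subtracting an integer from $\eta$, we may assume that $q$ divides $\eta\bar\eta$.

As $\eta/q\notin\mathfrak o_q$, there are $x,y\in I_q$ such that $e=\psi(x,\eta y)$ is a unit. Modulo $q$, the Gram matrix of $x,y,\eta x,\eta y$ has the form
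\[
\begin{pmatrix}*&D\\-D^{t}&0\end{pmatrix},\qquad D=\begin{pmatrix}0&e\\-e&0\end{pmatrix}.
\]
So these four vectors span an $\mathfrak o$-stable unimodular sublattice of rank four. We take for $\mathfrak a_q$ its orthogonal complement.
\end{proof}

We use these planes to choose $\Ecal$. With its $\mathfrak o$-action and its form, $\mathfrak a_q$ is isomorphic to a lattice in $k\otimes\Q_q$ with the form $\xi_q\Tr(\omega\bar xy)$, for some $\xi_q\in\Q_q^\times$. For almost all $q$ we can take the lattice to be $\Ocal_k\otimes\Z_q$, and then $\xi_q$ is a unit.

The idele class character of $k/\Q$ is nontrivial on $\R^\times$. So by class field theory, the finite idele $(\xi_q)$ is the product of some $\xi\in\Q^\times$ and the norm of a finite idele of $k$. Rescaling by this idele, we find a lattice $\mathfrak a\subset k$ whose completions, with the form $\xi\Tr(\omega\bar xy)$, are isomorphic to the $\mathfrak a_q$. For one of the two complex embeddings of $k$, this form is the Riemann form of the principal polarisation of $\C/\mathfrak a$.

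We let $\Ecal$ be the reduction at $\mathfrak l$ of the CM elliptic curve $\C/\mathfrak a$. It is supersingular, because $\ell$ is inert in $k$. It comes with an embedding $\mathfrak o\subset R$. Put
\[
V^\pm=\{x\in V\;:\;\omega x=\pm x\omega\}.
\]
The hermitian form takes values in $k$ on $V^+$, and $V=V^+\otimes_kB$. So $V^+$ is a positive definite hermitian space of dimension $3$ over $k$, and $G'_k$ is its special unitary group.

By Meyer's theorem there is $x\in V^+$ with $\langle x,x\rangle=1$. The group $G'_k(\Q_q)$ is transitive on the vectors of norm $1$ in $V^+\otimes\Q_q$. To prove \eqref{eq:local}, it remains to find such a vector in $\Lambda_q$. For $q\neq\ell$, the $\mathfrak o$-linear symplectic map
\[
T_q\Ecal=\mathfrak a\otimes\Z_q\cong\mathfrak a_q\subset T_qA
\]
is one.

At $\ell$, the ring $\mathfrak o_\ell$ is the unramified quadratic extension of $\Z_\ell$. Hence $\Lambda_\ell=\Lambda^+\oplus\Lambda^-$, where $\Lambda^\pm=\Lambda_\ell\cap(V^\pm\otimes\Q_\ell)$. Let $\varpi$ be a uniformiser of $R\otimes\Z_\ell$. Then $\overline\Lambda=\Lambda_\ell/\Lambda_\ell\varpi$ is a nondegenerate hermitian space over $\F_{\ell^2}$. The images of $\Lambda^+$ and $\Lambda^-$ in it are the two eigenspaces for the left action of $\mathfrak o/\ell\mathfrak o$, and they are orthogonal.

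Since $\widetilde A\cong\Ecal^3$, we have $\Lie\widetilde A=\overline\Lambda\otimes_{\F_{\ell^2}}\Lie\Ecal$. As $A$ is simple, $\Phi$ is not induced from $k$, so both characters of $\mathfrak o/\ell\mathfrak o$ occur in $\Lie\widetilde A$. Therefore the image of $\Lambda^+$ is a nonzero nondegenerate hermitian space. It follows that $\Lambda^+$ has a vector whose norm is a unit. Multiplying it by a suitable element of $\mathfrak o_\ell^\times$ gives a vector of norm $1$. This completes the proof of Proposition \ref{prop:elliptic}. \qed

\section{Proof of the Main Theorem}\label{sec:main}

Propositions \ref{prop:missing} and \ref{prop:closing} combine into the following alternative, valid for every $g\geq2$.

\begin{cor}\label{cor:alternative}
Let $E\neq K$ be a subfield and let $M\geq\max\{\ell\log\Delta,\hgt(E)\}$. At least one of the following holds.
\begin{enumerate}
\item For every $s\in G'_E(\Af)$, the lattice $s\Lambda$ is isometric to a lattice in the orbit.
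\item There is a subfield $E_1\subseteq K$ with $d_{E_1}<d_E$ and $\log\hgt(E_1)\ll(\log M)^2$.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:surj}]
Apply Corollary \ref{cor:alternative} with $E=\Q$ and $M=\ell\log\Delta$. In case (2) we would have $E_1\neq\Q$, and this is excluded by the hypothesis when $c(g)$ is large. So (1) holds. The lattices of the principally polarised superspecial varieties of dimension $g$ form a single genus \cite[Thm.~2.10]{IKO86}. Each of them is therefore isometric to $s\Lambda$ for some $s\in G'_\Q(\Af)$, and we conclude by Lemma \ref{lem:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:which}]
Let $A=\Jac(C)$, and let $\ell$ be a superspecial prime that is not bad for $C$. We must show that $\log\Delta\ll(\log\ell)^4$. Choose $\Ecal$ as in Proposition \ref{prop:elliptic}.

Every conjugate of $C$ has potentially good reduction at $\mathfrak l$. By Lemma \ref{lem:orbit}, each lattice in the orbit is then isometric to the lattice of the jacobian of a smooth curve over $\overline\F_\ell$. A vector of norm $1$ in such a lattice would split off $\Ecal$ as a polarised factor of the jacobian. This is impossible, since the theta divisor of a smooth curve is irreducible. By Proposition \ref{prop:elliptic}, case (1) of Corollary \ref{cor:alternative} fails for every $E\neq K$.

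Put $M=\ell\log\Delta$. Applying the corollary to $E=\Q$, we get a subfield $E_1\neq\Q$ with $\log\hgt(E_1)\ll(\log M)^2$. If $E_1\neq K$, we apply it again, to $E_1$ and $\max\{M,\hgt(E_1)\}$. By \eqref{eq:dims}, the subfield it produces must be $K$. In both cases $\log\hgt(K)\ll(\log M)^4$. By \eqref{eq:htK},
\[
\log\Delta\ll(\log\ell+\log\log\Delta)^4,
\]
and this implies $\log\Delta\ll(\log\ell)^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:primes}, there are more than $s$ superspecial primes below $((2+s)\log\Delta)^{O(1)}$. One of them is not bad. Theorem \ref{thm:which} then gives
\[
\log\Delta\ll(\log(2+s)+\log\log\Delta)^4,
\]
and hence $\log\Delta\ll(\log(2+s))^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Theorem \ref{thm:main} bounds $\Delta$ in terms of $\#S$. There are finitely many sextic orders of bounded discriminant. Each has finitely many CM types and finitely many classes of fractional ideals, so there are finitely many possible abelian varieties. Each of these has finitely many principal polarisations up to isomorphism, and Torelli's theorem finishes the proof.
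\end{proof}

\section{Two explicit examples}\label{sec:examples}

In this section, an $S$-unit is an element of $\Qbar$ that is a unit at all finite places not lying above $S$.

\subsection{Picard curves}

Consider the plane quartics
\[
y^3=x(x-1)(x-a)(x-b).
\]
If $a$, $b$, $a-1$, $b-1$ and $a-b$ are $S$-units, this model is smooth outside $S\cup\{3\}$. Each isomorphism class of curves comes from finitely many pairs $(a,b)$, since a curve of genus $3$ has finitely many automorphisms of order $3$. By Corollary \ref{cor:main}, only finitely many such pairs give a simple CM jacobian, whatever their degree over $\Q$.

\subsection{A family with non-simple jacobians}

The jacobian of the genus $3$ curve
\[
C_a:\quad y^4=x(x-1)(x-a)
\]
is isogenous to $\Ecal_a\times\Ecal_{-1}^2$, where $\Ecal_a$ is the Legendre curve $y^2=x(x-1)(x-a)$, see \cite{HS08}. Suppose that $\Ecal_a$ has complex multiplication. Then so does $\Jac(C_a)$. The $j$-invariant
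\[
j(\Ecal_a)=\frac{256\,(a^2-a+1)^3}{a^2(a-1)^2}
\]
is an algebraic integer, so $a$ and $a-1$ are $\{2\}$-units. Hence $C_a$ has good reduction outside $2$. Letting the CM field of $\Ecal_a$ vary, we obtain infinitely many CM curves of genus $3$ with no odd bad prime. The simplicity hypothesis in Theorem \ref{thm:main} and Corollary \ref{cor:main} therefore cannot be removed.

\end{document}
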